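\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{fact}{Fact}[section]
\newtheorem{definition}[fact]{Definition}
\newtheorem{theorem}[fact]{Theorem}
\newtheorem{lemma}[fact]{Lemma}
\newtheorem{corollary}[fact]{Corollary}
\newtheorem{remark}[fact]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\List}{\mathcal{L}}

\title{Round Hierarchies for Secret Key Capacity\\ and Distillable Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many rounds of public discussion are needed to generate a secret key when the messages may be arbitrarily long. Alice, Bob and an eavesdropper observe independent samples of a known source, and the secret key capacity is the best number of key bits per sample. It has been known since 1993 that two rounds can do better than one, and that two rounds give a positive rate whenever any number of rounds does. We show that no fixed number of rounds approximates the capacity within a constant factor. For every $r$ and $\eps>0$ we construct a source on which $r$ rounds attain the capacity from a single sample, while $r-1$ rounds attain at most an $\eps$ fraction of it, however many samples are processed together. The proof rests on a general theorem: an eavesdropper who holds a random list of candidates for the players' inputs has the same effect as a limit on communication. We also construct quantum states from which $r$ rounds of classical communication distill one EPR pair per copy, while $r-1$ rounds distill at most $\eps$ EPR pairs, or $\eps$ key bits, per copy. To our knowledge it was not known, for either task, that more than two rounds can ever increase the rate.
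\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Problem Definition}

This paper is about the role of interaction in \emph{secret key generation}, in the model of Maurer \cite{Mau93} and of Ahlswede and Csisz\'ar \cite{AC93}, and in its quantum counterpart, \emph{entanglement distillation}.

A \emph{source} is a distribution $\nu$ of a triple $(X,Y,Z)$ on a finite set. Alice, Bob and an eavesdropper Eve receive the $X$, $Y$ and $Z$ parts of $N$ independent samples. Alice and Bob have private randomness and talk over a public channel. An \emph{$r$-round protocol} consists of $r$ messages, sent alternately, each of which may be empty or arbitrarily long. We write $\Pi$ for the transcript. At the end the players output keys $K_A$ and $K_B$. A rate $\kappa$ is \emph{achievable} if for each $N$ there is a protocol, with keys in a set of size at least $2^{\kappa N}$, whose outcome is within total variation distance $o(1)$ of one in which $K_A=K_B$ is uniform and independent of $\Pi$ and of Eve's samples.

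Let $S_r^A(\nu)$ and $S_r^B(\nu)$ be the suprema of the rates achievable in $r$ rounds when Alice, respectively Bob, speaks first, and let $S_r(\nu)$ be the larger of the two. With no limit on rounds we obtain the \emph{secret key capacity} $S_\infty(\nu)$. Our subject is the sequence $S_1\le S_2\le\dots\le S_\infty$.

In the quantum problem Alice and Bob share $N$ copies of a bipartite state $\rho$. In each round one of them applies a local instrument with finitely many outcomes and announces the outcome. At the end each applies a local operation. The \emph{distillable entanglement} is the best rate at which they can produce EPR pairs with vanishing error. The \emph{distillable key} is the best rate of key bits against an Eve who holds a purification of the states.

\subsection{History}

Ahlswede and Csisz\'ar \cite{AC93} found a formula for $S_1$. Maurer \cite{Mau93} showed that interaction can give a positive rate when $S_1=0$. Orlitsky and Wigderson \cite{OW93} showed that $S_\infty>0$ already implies $S_2>0$; see \cite{GGK} for a proof. The lower bound of Gohari and Anantharam \cite{GA10} on $S_\infty$ uses any number of rounds, but it is not tight \cite{GGK}. We know of no earlier example with $S_2<S_\infty$.

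More is known when Eve has no samples and \emph{communication is limited}. Tyagi \cite{Tya13} separated one round from two, and Liu, Cuff and Verd\'u \cite{LCV} characterized the achievable rates for every $r$. Bafna, Ghazi, Golowich and Sudan \cite{BGGS} used pointer chasing to show that halving the number of rounds can increase the communication almost exponentially. Golowich and Sudan \cite{GS20} extended this to the amortized setting and separated $r$ rounds from $r+2$. These separations disappear when long messages are allowed, because a single message then achieves the capacity $I(X;Y)$.

In the quantum setting, Bennett, DiVincenzo, Smolin and Wootters \cite{BDSW} showed that two-way communication can distill entanglement when one-way communication cannot. Wilde \cite{Wil26} recently showed that two rounds beat one for distilling common randomness from isotropic states. Separations for every $r$ are known for \emph{exact} tasks on \emph{one copy}. Xin and Duan \cite{XD08} obtained them for state discrimination. Closest to our work, Chitambar and Hsieh \cite{CH17} obtained them for extracting a secret bit or an EPR pair, and asked whether the separation for their states survives asymptotically. Their proof uses a rank that every step must preserve, and so it does not cover protocols that process many copies with a small error.

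\subsection{Our Results}

We show that each additional round can increase the rate by an arbitrarily large factor.

\begin{theorem}[Round Hierarchy for Secret Key Capacity]\label{thm:main}
For every $r\ge1$ and $\eps\in(0,1)$ there are a positive integer $L$ and a source $\nu$, whose samples have $\mathrm{poly}(r/\eps)$ bits, such that:
\begin{enumerate}
\item From one sample, an $r$-round protocol with Bob first produces an $L$-bit key with no error and perfect secrecy. Moreover $S_r^B(\nu)=S_\infty(\nu)=L$.
\item $S_r^A(\nu)\le\eps L$. In particular $S_{r-1}(\nu)\le \eps L$ if $r\ge2$.
\end{enumerate}
\end{theorem}

By \cite{OW93}, the bound on $S_{r-1}$ cannot be replaced by $0$ for $r\ge3$. In fact monotonicity is the only constraint on the sequence of capacities, up to approximation.

\begin{corollary}\label{cor:profile}
For all reals $0\le a_1\le\dots\le a_q$ and $\eps>0$ there is a source with $|S_r-a_r|\le\eps$ for every $r\le q$, and with $S_\infty=S_q$.
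\end{corollary}

Behind these results is a way to turn \emph{any} tradeoff between communication and rounds into a statement about capacities. Let $\mu$ be a distribution of pairs $(X,Y)$, and let $s>0$. Let $\Gamma_r^A(\mu,s)$ be the supremum of the key rates $\kappa$ that are achievable from $\mu$, when Eve has no samples, by $r$-round protocols with Alice first that communicate at most $s-\kappa$ bits per sample. Define $\Gamma_r^B$ likewise.

\begin{theorem}[An Eavesdropper Simulates a Communication Limit]\label{thm:equiv}
Let $\nu_L$ be the source in which Eve receives a list of $\lfloor2^{sL}\rfloor$ independent samples of $\mu^L$, and Alice and Bob receive the two halves of a uniformly random entry of the list. Then for every $r\ge1$,
\[
\lim_{L\to\infty}\frac{S_r^A(\nu_L)}{L}=\Gamma_r^A(\mu,s),\qquad
\lim_{L\to\infty}\frac{S_r^B(\nu_L)}{L}=\Gamma_r^B(\mu,s).
\]
\end{theorem}

The quantum hierarchy uses a different construction, and its upper bound holds even if Eve sees only the transcript.

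\begin{theorem}[Round Hierarchy for Distillable Entanglement]\label{thm:quantum}
For every $r\ge1$ and $\eps\in(0,1)$ there is a bipartite state $\rho$ on $O(r^2\eps^{-1}\log(2/\eps))$ qubits such that:
\begin{enumerate}
\item An $r$-round protocol with Bob first turns one copy of $\rho$ into an exact EPR pair.
\item For every $N$, every $r$-round protocol on $\rho^{\otimes N}$ with Alice first, followed by local measurements with outcomes $K_A$ and $K_B$, satisfies $I(K_A;K_B\mid\Pi)\le\eps N$.
\end{enumerate}
Hence the distillable entanglement and the distillable key are at least $1$ with $r$ rounds, and at most $\eps$ with $r-1$ rounds.
\end{theorem}

Our sources and states grow with $r$. We do not decide whether one fixed finite source can have $S_r<S_\infty$ for all $r$.

\subsection{Brief Overview of Construction and Proofs}

As in \cite{BGGS}, the players find their key by following a chain of pointers through tables that they hold alternately. With long messages they could simply publish the tables. To prevent this we give Eve all the table entries \emph{off} the chain, masked by a random linear function of the key. Following the chain then tells her nothing new, while publishing the other entries tells her the key.

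The difficulty is that a protocol need not treat the samples one at a time. It may publish sums of tables, sacrifice some samples to help with others, or use part of the key to encrypt later messages. We deal with all such strategies through one property: Eve can narrow the inputs down to a list whose wrong entries look random. Given the inputs and the transcript, we choose a set $G$ of samples that maximizes the log-likelihood of the transcript given those samples, less a charge per sample. The choice resembles the decompositions into fixed and dense coordinates in \cite{GLMWZ,CDGS}. Maximality implies both that Eve almost knows the samples in $G$ and that the transcript reveals little about the rest (Lemma~\ref{lem:G}).

The set $G$ depends on both inputs, so conditioning on it destroys the structure of a protocol. However, $G$ is described by $N$ bits, while each sample is a block of $L\gg1$ pointer chasing instances. We show that a perturbation this small still leaves a protocol for a single instance with about the same performance (Theorem~\ref{thm:stable}). Here we adapt the change of measure method of Tyagi and Watanabe \cite{TW}. It remains to bound protocols for one instance that reveal little information, which is a variant of the standard analysis of pointer chasing \cite{NW93,KNTZ}.

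In the quantum construction each pointer is stored in a basis named by the previous pointer, and the last pointer says where an EPR pair is hidden. This iterates the locking effect of \cite{DHLST}. A player who measures too early learns almost nothing, so no eavesdropper is needed to discourage long messages. As in the view of locking in \cite{AL}, we compare the state with the maximally mixed state.

\paragraph{Organization of Rest of the Paper.}
Section~\ref{sec:constr} gives the constructions and the protocols that use them. Section~\ref{sec:reduction} reduces the capacity to a problem about one sample and proves Theorem~\ref{thm:equiv}, assuming Theorem~\ref{thm:stable}. Section~\ref{sec:pointer} treats pointer chasing and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:profile}. Section~\ref{sec:stable} proves Theorem~\ref{thm:stable}, and Section~\ref{sec:quantum} proves Theorem~\ref{thm:quantum}.

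\section{Construction}\label{sec:constr}

Logarithms have base $2$, all random variables take finitely many values, and $[n]=\{1,\dots,n\}$. We write $\Delta(P,Q)$ for total variation distance and $D(P\|Q)$ for relative entropy, and use Pinsker's inequality in the form $\Delta\le\sqrt D$.

A classical protocol is specified by the conditional distribution of each message, and of each output, given the player's own input and the earlier messages. Given the inputs, the probability of a transcript and outputs is therefore a product of a factor depending on Alice's input and a factor depending on Bob's. For any jointly distributed $(X,Y,U)$ put
\[
\cost(U)=I(U;X\mid Y)+I(U;Y\mid X),\qquad \gain(U)=I(X;Y)-I(X;Y\mid U).
\]
The chain rule gives $\cost(U)+\gain(U)=I(U;X,Y)$. We use the same letter for a protocol and its transcript.

\begin{fact}\label{fact:basic}
(a) If $A$ and $B$ are independent given $C$ under $Q$, then $I_P(A;B\mid C)\le D(P\|Q)$.

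(b) If $A$ takes at most $a$ values and two distributions of $(A,C)$ are at distance $\tau$, then their values of $H(A\mid C)$ differ by at most $h(\tau)+\tau\log a\le\sqrt\tau\log(4a)$. Here $h$ is the binary entropy.
\end{fact}

\begin{proof}
(a) We have $I_P(A;B\mid C)\le\E_P\log\frac{P(A\mid B,C)}{Q(A\mid C)}$, and this is one term in the chain rule for $D(P\|Q)$. (b) Couple the two pairs so that they are equal outside an event of probability $\tau$. Condition on the indicator of that event, and use $h(\tau)\le2\sqrt\tau$.
\end{proof}

\subsection{The Classical Source}

In both constructions there are levels $0,1,\dots,r$. Alice owns the odd levels and Bob owns the even levels.

\begin{definition}[The Pointer Source $\mu_{r,n}$]
Let $n\ge16$ be a power of two. Level $0$ is a pointer $i_0\in[n]$. For $1\le t<r$, level $t$ is a table $f_t:[n]\to[n]$. Level $r$ is a table $f_r:[n]\to\{0,1\}$. All levels are uniform and independent. Put $i_t=f_t(i_{t-1})$. Each player receives the levels that he or she owns, and the player who does not own level $r$ also receives the bit $b=i_r$.
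\end{definition}

Equivalently, $\mu_{r,n}$ is the uniform distribution on all pairs of inputs, conditioned on the event $b=i_r$, which has probability $1/2$. Both marginals are uniform, so $I(X;Y)=1$.

\begin{definition}[The Masked Source]\label{def:masked}
Alice and Bob receive $L$ independent samples of $\mu_{r,n}$. These correspond bijectively to three independent uniform bit strings: $\mathbf i$ lists the pointers $i_0,\dots,i_{r-1}$ of all the samples, $\mathbf b$ lists the bits $b$, and $\mathbf e$ lists all table entries other than the entries $f_t(i_{t-1})$, in a fixed order. Eve receives
\[
Z=(\mathbf i,\ M,\ \mathbf e+M\mathbf b),
\]
where $M$ is an independent uniform matrix over $\F_2$ of the appropriate shape.
\end{definition}

\begin{lemma}\label{lem:honest}
One sample of the masked source gives a perfect $L$-bit key in $r$ rounds with Bob first, and $S_r^B=S_\infty=L$.
\end{lemma}

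\begin{proof}
In round $t$ the owner of level $t-1$ sends $i_{t-1}$, for all $L$ instances. The owner of level $r$ then computes $\mathbf b$, which the other player already has. The transcript is $\mathbf i$. Since $\mathbf e$ is uniform, $\mathbf b$ is independent of $Z$, and $Z$ includes $\mathbf i$. Finally $S_\infty\le I(X;Y)=L$ by \cite{Mau93,AC93}.
\end{proof}

\subsection{The Quantum State}

Let $d=4^q$ with $q\ge1$. The space $\mathbb C^d$ has $d+1$ mutually unbiased bases \cite{WF89}. Their $d(d+1)$ vectors $\psi$ satisfy \cite{KR05}
\begin{equation}\label{eq:design}
\sum_\psi|\psi\rangle\langle\psi|\otimes|\psi\rangle\langle\psi|=\mathsf I+\mathrm{SWAP}.
\end{equation}
Index $d$ of these bases by $u\in\F_d$, and write $|v;u\rangle$, $v\in\F_d$, for the vectors of basis $u$.

We also need $d$ different ways to place a qubit inside $q+1$ qubits. Let $\mathsf I,\mathsf X,\mathsf Y,\mathsf Z$ be the Pauli matrices. Index the Hermitian Pauli operators on $q$ qubits as $W_u$, $u\in\F_d$, so that $W_uW_{u'}$ is proportional to $W_{u+u'}$. Fix $\alpha\in\F_d\setminus\{0,1\}$ and set
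\[
O_{u,\mathsf X}=W_u\otimes\mathsf X,\qquad
O_{u,\mathsf Z}=\begin{cases}W_{\alpha u}\otimes\mathsf Z&\text{if $W_u$ and $W_{\alpha u}$ commute,}\\ W_{\alpha u}\otimes\mathsf I&\text{otherwise.}\end{cases}
\]
Let $O_{u,\mathsf Y}=\sqrt{-1}\,O_{u,\mathsf X}O_{u,\mathsf Z}$, and let $O_{u,\mathsf I}$ be the identity. These operators have two properties.
\begin{enumerate}
\item[(O1)] $O_{u,\mathsf X}$ and $O_{u,\mathsf Z}$ are anticommuting Hermitian unitaries. So some unitary depending on $u$ conjugates $O_{u,p}$ to $\mathsf I\otimes p$ for all four letters $p$.
\item[(O2)] For fixed $p\ne\mathsf I$, the $d$ operators $O_{u,p}$ are orthogonal in the trace inner product. This holds because multiplication by $1$, $\alpha$ and $1+\alpha$ permutes $\F_d$.
\end{enumerate}
On a register $\mathsf T$ of $q+1$ qubits and a single qubit $\mathsf C$, define
\[
\tau_u=\frac1{4\sqrt d}\sum_{p\in\{\mathsf I,\mathsf X,\mathsf Y,\mathsf Z\}}O_{u,p}\otimes p^{\top}.
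\]
An EPR pair has density matrix $\frac14\sum_pp\otimes p^\top$. By (O1), $\tau_u$ is therefore an EPR pair together with $q$ maximally mixed qubits, up to a unitary on $\mathsf T$. In particular $\tau_u$ is at most $4$ times the maximally mixed state.

\begin{definition}[The Locked State]\label{def:state}
Choose $i_0,\dots,i_{r-1}\in\F_d$ uniformly and independently, and put $i_{-1}=0$. For $0\le t<r$, the owner of level $t$ holds a register $\mathsf R_t$ in the state $|i_t;i_{t-1}\rangle$. The owner of level $r$ holds $\mathsf T$, the other player holds $\mathsf C$, and $\mathsf{TC}$ is in the state $\tau_{i_{r-1}}$. The state $\rho$ is the average over the pointers.
\end{definition}

\begin{lemma}\label{lem:qhonest}
One copy of $\rho$ gives an exact EPR pair in $r$ rounds with Bob first.
\end{lemma}

\begin{proof}
In round $t$ the owner of level $t-1$ measures $\mathsf R_{t-1}$ in the basis $i_{t-2}$ and announces the outcome, which is $i_{t-1}$. After round $r$ the owner of $\mathsf T$ knows $i_{r-1}$ and applies the unitary from (O1).
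\end{proof}

\section{Reduction to Protocols for One Sample}\label{sec:reduction}

Throughout this section $\mu$ is a distribution on a finite set $\Omega=\mathcal X\times\mathcal Y$. The first speaker is fixed, and we omit the superscripts $A$ and $B$.

We use the following result of Liu, Cuff and Verd\'u \cite[Theorem~1]{LCV}. Suppose that Eve has no samples. The set of pairs (communication rate $c$, key rate $\kappa$) achievable from $\mu$ in $r$ rounds, with messages of fixed length, is the closure of the set of pairs with $c\ge\cost(U)$ and $\kappa\le\gain(U)$. Here $U$ ranges over $r$-round protocols on \emph{one} sample of $\mu$. Consequently
\begin{equation}\label{eq:Gamma}
\Gamma_r(\mu,s)=\sup_U\ \min\{\gain(U),\ s-\cost(U)\}.
\end{equation}
For Theorem~\ref{thm:main} and Corollary~\ref{cor:profile}, one may take \eqref{eq:Gamma} as the definition of $\Gamma_r$.

\subsection{Eavesdroppers with a Shortlist}

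\begin{definition}
Consider a source in which $W=(X,Y)$ has distribution $\mu^L$, and let $k\ge0$. Eve has a \emph{$k$-shortlist} if $Z$ determines a subset $\List(Z)$ of the support of $\mu^L$ that always contains $W$, and
\[
\Pr[w'\in\List(Z)\mid W=w]\le2^k\mu^L(w')\qquad\text{for all $w'\ne w$ in the support.}
\]
\end{definition}

\begin{lemma}\label{lem:examples}
In the source of Theorem~\ref{thm:equiv}, Eve has an $sL$-shortlist. The same holds in the masked source, with $s=r\log n+1$.
\end{lemma}

\begin{proof}
The first claim is a union bound over the other entries of the list. For the second, Eve lists the triples $(\mathbf i,\mathbf b',\mathbf e')$ with $\mathbf e'+M\mathbf b'=\mathbf e+M\mathbf b$. A wrong triple on this list must have $\mathbf b'\ne\mathbf b$. In that case $M(\mathbf b+\mathbf b')$ is uniform, so the triple is listed with probability at most $2^{-|\mathbf e|}$. This equals $2^{sL}\mu^L(w')$, because $|\mathbf i|+|\mathbf b|=sL$.
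\end{proof}

Now fix a protocol on $N$ samples of a source with a $k$-shortlist. From here on $W=(W_1,\dots,W_N)$ denotes the players' inputs and $Z=(Z_1,\dots,Z_N)$ denotes Eve's. For $A\subseteq[N]$ put
\[
\phi_A(\pi,w_A)=\Pr[\Pi=\pi\mid W_A=w_A],\qquad p_A=\phi_A(\Pi,W_A).
\]
Let $G$ be the first set $A$, in some fixed order, that maximizes $2^{-k|A|}p_A$. Thus $G$ is a function of $(W,\Pi)$.

\begin{lemma}\label{lem:G}
We have
\[
H(G,W_G\mid\Pi,Z)\le2N\qquad\text{and}\qquad H(W\mid\Pi,Z)\le(k+1)N-\E\log\frac{p_{[N]}}{p_G}.
\]
\end{lemma}

\begin{proof}
Let $A$ be any set that is a function of $(W,\Pi)$. Let $T$ be the sum of $\phi_A(\Pi,w_A)$ over all $w_A\in\prod_{j\in A}\List(Z_j)$. On this product of lists, $\phi_A(\Pi,\cdot)/T$ is a probability distribution determined by $(A,\Pi,Z)$. Hence
\[
H(W_A\mid A,\Pi,Z)\le\E\log(T/p_A).
\]
Group the terms of $T$ by the set $B\subseteq A$ on which $w_A$ agrees with $W_A$. Given $(W,\Pi)$, the $Z_j$ are independent and have their original conditional distributions given the $W_j$. The shortlist property gives
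\begin{align*}
\E[T\mid W,\Pi]&\le\sum_{B\subseteq A}2^{k|A\setminus B|}\sum_{w_{A\setminus B}}\phi_A\big(\Pi,(W_B,w_{A\setminus B})\big)\prod_{j\in A\setminus B}\mu^L(w_j)\\
&=\sum_{B\subseteq A}2^{k|A\setminus B|}\,p_B\ \le\ 2^N\,2^{k(|A|-|G|)}\,p_G.
\end{align*}
The equality uses the independence of the $W_j$, and the last step uses the maximality of $G$. By Jensen's inequality,
\[
H(W_A\mid A,\Pi,Z)\le N+\E\Big[k(|A|-|G|)+\log\frac{p_G}{p_A}\Big].
\]
For the first claim take $A=G$ and add $H(G)\le N$. For the second take $A=[N]$.
\end{proof}

\subsection{The Upper Bound on Capacity}

The next theorem, proved in Section~\ref{sec:stable}, extracts a protocol for one sample from any distribution that is close to that of a protocol for many samples. A \emph{public coin} is a random variable, independent of the inputs, that both players know from the start.

\begin{theorem}\label{thm:stable}
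Let $Q$ be the distribution of $(R,X,Y,\Pi,K,K')$ when an $r$-round protocol with public coin $R$ is run on $(X,Y)\sim\mu^m$. Here $K$ is the output of the last speaker and $K'$ is that of the other player. Let $P$ be any distribution with $D(P\|Q)\le\delta m$, where $\delta\le1/(r+7)$. Then there is an $r$-round protocol $U$ on one sample of $\mu$, with the same first speaker, such that
\begin{align*}
\gain(U)&\ge\frac1m\,I_P(K;K'\mid R,\Pi)-\xi,\\
\cost(U)&\le\frac1m\Big(\E_P\log\frac{Q(\Pi\mid R,X,Y)}{Q(\Pi\mid R)}+H_P(K\mid K')\Big)+\xi,
\end{align*}
where $\xi=5((r+7)\delta)^{1/4}\log(4|\Omega|)$.
\end{theorem}

\begin{theorem}\label{thm:converse}
Let $L\ge r+7$. Let $\nu$ be a source in which the players' inputs have distribution $\mu^L$ and Eve has an $sL$-shortlist. Then
\[
\frac{S_r(\nu)}L\le\Gamma_r(\mu,s)+6\Big(\frac{r+7}L\Big)^{1/4}\log(4|\Omega|).
\]
\end{theorem}

\begin{proof}
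Fix an $r$-round protocol on $N$ samples. Let $K$ be the key of the last speaker and $K'$ the other key, and put
\[
\ell=H(K\mid\Pi,Z)-2H(K\mid K').
\]
For protocols that achieve a rate $\kappa$, Fact~\ref{fact:basic}(b) gives $\ell\ge(\kappa-o(1))N$. So it suffices to bound $\ell/(NL)$.

Let $k=sL$ and $R=(G,W_G)$. The first part of Lemma~\ref{lem:G} gives $H(K\mid\Pi,Z)\le H(K\mid R,\Pi)+2N$. Hence
\begin{equation}\label{eq:l1}
\ell\le I(K;K'\mid R,\Pi)+2N.
\end{equation}
The two keys are independent given $(W,\Pi,Z)$. So the second part of the lemma gives
\begin{equation}\label{eq:l2}
\ell+H(K\mid K')\le I(K;K'\mid\Pi,Z)\le H(W\mid\Pi,Z)\le(k+1)N-\E\log\frac{p_{[N]}}{p_G}.
\end{equation}

Obtain $\widehat W$ from $W$ by replacing each $W_j$ with $j\in G$ by a fresh sample of $\mu^L$. Let $P$ be the distribution of $(R,\widehat W,\Pi,K,K')$. Let $Q$ be the distribution of the same variables in the following protocol on inputs $\widehat W\sim\mu^{NL}$. The public coin consists of a \emph{uniformly random} set $G\subseteq[N]$ and independent samples $W_G$. The players run the given protocol, using $W_j$ for $j\in G$ and $\widehat W_j$ for $j\notin G$.

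At every point, $P$ equals $2^NQ$ times the indicator that $G$ is the maximizer for the inputs used and the transcript. Hence $D(P\|Q)\le N$. Also $Q(\Pi\mid R,\widehat W)=p_{[N]}$ and $Q(\Pi\mid R)=p_G$. Apply Theorem~\ref{thm:stable} with $m=NL$ and $\delta=1/L$. By \eqref{eq:l1} and \eqref{eq:l2}, the resulting protocol satisfies
\[
\gain(U)\ge\frac\ell{NL}-\frac2L-\xi,\qquad\cost(U)\le s+\frac1L-\frac\ell{NL}+\xi.
\]
By \eqref{eq:Gamma}, $\ell/(NL)\le\Gamma_r(\mu,s)+\xi+2/L$. This implies the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
The upper bound follows from Lemma~\ref{lem:examples} and Theorem~\ref{thm:converse}.

For the lower bound let $0<\kappa<\Gamma_r(\mu,s)$. By \cite{LCV} there are $\gamma>0$ and, for large $L$, an $r$-round protocol on $\mu^L$ with the following properties. It generates a key of $\lfloor\kappa L\rfloor$ bits, with error $o(1)$, against an Eve who has no samples. The pair $(\Pi,K)$ takes at most $2^{(s-\gamma)L}$ values, where $K$ is the key of the last speaker.

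Run this protocol on one sample of $\nu_L$, and let $M=\lfloor2^{sL}\rfloor$. For each value $v$, the probability $\Pr[(\Pi,K)=v\mid Z]$ is an average of $M$ independent variables in $[0,1]$, each with mean $p(v)=\Pr[(\Pi,K)=v]$. Its variance is at most $p(v)/M$. So the distance of $(\Pi,K)$ from being independent of $Z$ is at most
\[
\sum_v\sqrt{p(v)/M}\le\sqrt{2^{(s-\gamma)L}/M}=o(1).
\]
By Fact~\ref{fact:basic}(b), $H(K\mid\Pi,Z)-H(K\mid K')\ge\kappa L-o(L)$.

Now run the protocol in parallel on many samples of $\nu_L$. One further message from the holder of $K$ achieves the key rate $H(K\mid\Pi,Z)-H(K\mid K')$; see \cite{AC93} and \cite[Chapter~17]{CK11}. This message can be appended to round $r$.
\end{proof}

\section{The Pointer Chasing Problem}\label{sec:pointer}

We now bound the gain of a protocol for one sample of $\mu_{r,n}$ in which the wrong player starts.

\begin{lemma}\label{lem:pointer}
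Every $r$-round protocol $U$ on one sample of $\mu_{r,n}$, with Alice first, satisfies
\[
\gain(U)\le\frac{4(\cost(U)+r+1)}{\sqrt n}+\frac{8r^{3/2}}{n^{1/4}}.
\]
\end{lemma}

\begin{proof}
Let $P$ be the distribution of $(X,Y,U)$. Let $Q$ be the distribution when the same protocol is run on independent uniform inputs. Then $P=2Q$ on the event $b=i_r$, and $P=0$ elsewhere.

\emph{Step 1: Gain requires distinguishing.} Under $Q$ the inputs are independent given $U$. Expanding the logarithm in $I_P(X;Y\mid U)$ therefore gives
\[
\gain(U)=D(P_{XU}\|Q_{XU})+D(P_{YU}\|Q_{YU})-D(P_U\|Q_U).
\]
All likelihood ratios lie in $[0,2]$, where $x\log x\le2\max(x-1,0)$. Hence
\begin{equation}\label{eq:gainTV}
\gain(U)\le2\Delta(P_{XU},Q_{XU})+2\Delta(P_{YU},Q_{YU}).
\end{equation}

\emph{Step 2: Truncation.} The cost is measured under $P$, but we need to control the information revealed under $Q$. Let $\iota_t$ be the logarithm of the ratio between the probability of message $U_t$ given the sender's input and $U_{<t}$, and $P(U_t\mid U_{<t})$. Define a protocol $U'$ that runs $U$ until a sender finds $\iota_t>\sqrt n$. That message and all later ones are replaced by a symbol $\bot$.

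We have $\sum_t\E_P\iota_t=I_P(U;X,Y)\le\cost(U)+1$. The negative part of each $\iota_t$ has expectation at most $1$, since $x\log(1/x)\le1$. By Markov's inequality, $\bot$ occurs under $P$ with probability at most
\[
\eta=(\cost(U)+r+1)/\sqrt n.
\]
For every input, the distribution of a message of $U'$ is at most $2^{\sqrt n+1}$ times the equal mixture of $P(\cdot\mid U_{<t})$ and the point mass at $\bot$. Hence $I_Q(U';X,Y)\le r(\sqrt n+1)$.

\emph{Step 3: The pointer stays hidden.} In this step all probabilities are under $Q$. For $0\le t\le r$ let
\[
V_t=(b,\ U'_1,\dots,U'_t,\ i_0,\dots,i_{t-1}).
\]
Let $\delta_t$ be the expected distance from uniform of the distribution of $i_t$ given $V_t$. Then $\delta_0=0$. We claim that $\delta_t\le\delta_{t-1}+\gamma$, where $\gamma=2\sqrt r\,n^{-1/4}$.

Let $T=(V_{t-1},U'_t)$, so that $V_t=(T,i_{t-1})$. The inputs are independent given any of $V_{t-1}$, $T$ and $V_t$, since each component is computed by one player from earlier components. Given $V_{t-1}$, the pointer $i_{t-1}$ is a function of one player's input. Both $f_t$ and $U'_t$ come from the \emph{other} player, because Alice speaks first. So $i_{t-1}$ is independent of $(f_t,U'_t)$ given $V_{t-1}$.

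Let $g(T,i)\in[0,1]$ be the distance from uniform of the distribution of $f_t(i)$ given $T$. By the independence just noted, Pinsker's inequality, and the independence of the entries of $f_t$,
\[
\delta_t=\E\,g(T,i_{t-1})\le\delta_{t-1}+\frac1n\sum_{i\in[n]}\E\,g(T,i)\le\delta_{t-1}+\sqrt{I(f_t;T)/n}.
\]
Finally $I(f_t;T)\le r(\sqrt n+1)+r\log n+1\le3r\sqrt n$. This proves the claim, so $\delta_t\le t\gamma$.

\emph{Step 4: The final views.} For any function $E$ of $(X,Y,U')$,
\[
\Delta(P_E,Q_E)=\E_Q\big|Q(b=i_r\mid E)-\tfrac12\big|,
\]
and this cannot decrease when variables are added to $E$. Take $E$ to be one player's input together with $U'$.

For the player who holds $b$, add $V_r$ to $E$. The bit $i_r$ then has its distribution given $V_r$, so the distance is at most $\delta_r\le r\gamma$. For the player who holds $f_r$, add $V_{r-1}$. This fixes $b$ and $f_r$, and leaves $i_{r-1}$ with its distribution given $V_{r-1}$. So the distance is at most
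\[
\delta_{r-1}+\E\Big|\frac1n\sum_if_r(i)-\frac12\Big|\le(r-1)\gamma+\frac1{2\sqrt n}\le r\gamma.
\]

To return to $U$, let $\mathcal E$ be an event about one player's input and the transcript. Let $\mathcal E'$ be the event that $U'$ contains no $\bot$ and satisfies $\mathcal E$. Then
\[
P(\mathcal E)\le P(\mathcal E')+\eta\le Q(\mathcal E')+r\gamma+\eta\le Q(\mathcal E)+r\gamma+\eta.
\]
Now \eqref{eq:gainTV} gives $\gain(U)\le4\eta+4r\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the masked source. Part (1) is Lemma~\ref{lem:honest}.

For part (2) let $s=r\log n+1$. Protocols of cost above $s$ contribute negative values to \eqref{eq:Gamma}. So Lemma~\ref{lem:pointer} gives $\Gamma_r^A(\mu_{r,n},s)=O(r^{3/2}n^{-1/4})$, which is at most $\eps/2$ for some $n=O(r^6/\eps^4)$. We have $\log|\Omega|=O(rn\log n)$. By Lemma~\ref{lem:examples} and Theorem~\ref{thm:converse}, the choice $L=\lceil(r+7)(12\log(4|\Omega|)/\eps)^4\rceil$ gives $S_r^A\le\eps L$. All three parts of a sample then have $\mathrm{poly}(r/\eps)$ bits.

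Any $(r-1)$-round protocol becomes an $r$-round protocol with Alice first after adding an empty message. So $S_{r-1}\le\eps L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:profile}]
Giving all three parties a blank symbol with probability $1-p$, in place of a sample, multiplies every $S_r$ by $p$. (For the upper bound, the first speaker can simulate the pattern of blanks and announce it.) By rational approximation and scaling, it therefore suffices to treat integers $a_r$ and to make $S_r/L$ arbitrarily close to $a_r$ for some $L\ge1$.

Put $a_0=0$. Let $\mu$ be the product, over $t\le q$, of $a_t-a_{t-1}$ copies of $\mu_{t,n}$. Mask $\mu^L$ as in Definition~\ref{def:masked}, with $\mathbf i,\mathbf b,\mathbf e$ collecting the data of all the factors. The proof of Lemma~\ref{lem:examples} gives an $sL$-shortlist with $s=O(\log n)$. The protocol of Lemma~\ref{lem:honest} gives $S_r\ge a_rL$, and $S_\infty\le I(X;Y)=a_qL$.

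Let $U$ be an $r$-round protocol for one sample of $\mu$, with either first speaker and with cost at most $s$. Write $(X_j,Y_j)$ for the factors of the sample. Then $U^{(j)}=(X_{<j},Y_{>j},U)$ is an $r$-round protocol for factor $j$: the first speaker samples and announces $(X_{<j},Y_{>j})$, and each player samples the rest of his or her input privately. The chain rule inequalities \eqref{eq:chain} below, with the independence of the factors, give
\[
\gain(U)\le\sum_j\gain(U^{(j)}),\qquad\sum_j\cost(U^{(j)})\le\cost(U).
\]
A factor $\mu_{t,n}$ with $t\le r$ has gain at most $1$. A factor with $t>r$ has gain $o(1)$ as $n\to\infty$, by Lemma~\ref{lem:pointer}. Hence $\Gamma_r(\mu,s)\le a_r+o(1)$. Choose $n$ large, then $L$ large, and apply Theorem~\ref{thm:converse}.
\end{proof}

\section{Proof of Theorem~\ref{thm:stable}}\label{sec:stable}

By symmetry, assume that Alice is the last speaker. All entropies and expectations are under $P$. Let $V=(R,\Pi,K)$. We first bound the gain and cost of $V$, then pass to one coordinate, and finally repair the result so that it is a true protocol.

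\subsection{Gain and Cost on $m$ Samples}

For any variables $C$ and $M$, the chain rule gives
\[
\gain(C,M)-\gain(C)=I(M;Y\mid C)-I(M;Y\mid X,C).
\]
Suppose that $M$ is $R$, a message of Alice, or $K$, and that $C$ is the part of $V$ preceding it. Then the last term is at most $\delta m$, by Fact~\ref{fact:basic}(a). The same holds for Bob's messages with $X$ and $Y$ exchanged. Hence
\begin{equation}\label{eq:gainPi}
\gain(R,\Pi)\ge-(r+1)\delta m.
\end{equation}
Fact~\ref{fact:basic}(a) also gives $I(K;K'\mid Y,R,\Pi)\le\delta m$. It follows that
\[
I(K;Y\mid R,\Pi)\ge I(K;K'\mid R,\Pi)-\delta m,\qquad H(K\mid Y,R,\Pi)\le H(K\mid K')+\delta m.
\]
The first of these, with \eqref{eq:gainPi} and the identity above for $M=K$, yields
\begin{equation}\label{eq:gainV}
\gain(V)\ge I(K;K'\mid R,\Pi)-(r+3)\delta m.
\end{equation}
The second yields
\[
\cost(V)-\cost(R,\Pi)=I(K;X\mid Y,R,\Pi)+I(K;Y\mid X,R,\Pi)\le H(K\mid K')+2\delta m.
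\]
Next, $I(R;X,Y)\le\delta m$, and
\[
I(\Pi;X,Y\mid R)\le\E\log\frac{P(\Pi\mid R,X,Y)}{Q(\Pi\mid R)}\le\E\log\frac{Q(\Pi\mid R,X,Y)}{Q(\Pi\mid R)}+\delta m.
\]
Since $\cost(R,\Pi)=I(R,\Pi;X,Y)-\gain(R,\Pi)$, these bounds and \eqref{eq:gainPi} give
\begin{equation}\label{eq:costV}
\cost(V)\le\E\log\frac{Q(\Pi\mid R,X,Y)}{Q(\Pi\mid R)}+H(K\mid K')+(r+5)\delta m.
\end{equation}

\subsection{Passing to One Coordinate}

We use the standard embedding of one coordinate, as in \cite{BR11}. Let $J\in[m]$ be uniform and independent of everything else. Put
\[
U_0=(J,R,X_{<J},Y_{>J}),\qquad U_t=\Pi_t\quad(1\le t\le r),\qquad U_{r+1}=K.
\]
Let $U=(U_0,\dots,U_{r+1})$, and let $\bar P$ be the distribution of $(X_J,Y_J,U)$. Expanding the relative entropy shows that
\begin{equation}\label{eq:marg}
\big[mH(X_J,Y_J)-H(X,Y)\big]+mD(\bar P_{X_JY_J}\|\mu)=D(P_{XY}\|\mu^m)\le\delta m,
\end{equation}
and both terms on the left are nonnegative. Also $H(X)\le mH(X_J)$ and $H(Y)\le mH(Y_J)$. Therefore
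\[
mI(X_J;Y_J)\ge I(X;Y)-\delta m,\qquad mH(X_J\mid Y_J)\le H(X\mid Y)+\delta m,
\]
and symmetrically for $H(Y_J\mid X_J)$. For any joint distribution, the chain rule gives
\begin{equation}\label{eq:chain}
\begin{aligned}
\sum_jI(X_j;Y_j\mid X_{<j},Y_{>j},V)&\le I(X;Y\mid V),\\
\sum_jH(X_j\mid X_{<j},Y_{\ge j},V)&\ge H(X\mid Y,V),\\
\sum_jH(Y_j\mid X_{\le j},Y_{>j},V)&\ge H(Y\mid X,V).
\end{aligned}
\end{equation}
For the first line, expand the right side as $\sum_{i,j}I(X_i;Y_j\mid X_{<i},Y_{>j},V)$ and keep the terms with $i=j$. The three left sides equal $mI(X_J;Y_J\mid U)$, $mH(X_J\mid Y_J,U)$ and $mH(Y_J\mid X_J,U)$. So, with respect to the inputs $(X_J,Y_J)$,
\begin{equation}\label{eq:single}
\gain_{\bar P}(U)\ge\frac{\gain(V)}m-\delta,\qquad\cost_{\bar P}(U)\le\frac{\cost(V)}m+2\delta.
\end{equation}

\subsection{Repairing the Protocol}

Assign $U_0$ to the first speaker, $U_{r+1}$ to the last speaker, and every other $U_t$ to its sender. Define $P^\circ$ by drawing the inputs from $\mu$, and letting the assigned player generate $U_t$ from its conditional distribution under $\bar P$ given that player's input and $U_{<t}$. Where this conditional distribution is undefined, choose it arbitrarily. This is an $r$-round protocol with the same first speaker, because $U_0$ joins the first message and $U_{r+1}$ joins the last. By the chain rule,
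\[
D(\bar P\|P^\circ)=D(\bar P_{X_JY_J}\|\mu)+\sum_{t=0}^{r+1}\theta_t.
\]
Here $\theta_t=I(U_t;Y_J\mid X_J,U_{<t})$ if $U_t$ is assigned to Alice, with $X$ and $Y$ exchanged if it is assigned to Bob.

We claim that $\theta_t\le\delta$. Suppose that $U_t$ is Alice's, and let $C=(R,U_1,\dots,U_t)$. Under $Q$, the conditional distribution of $Y_{\le j}$ given $(X,Y_{>j},C)$ is proportional to $\prod_{i\le j}\mu(X_i,Y_i)$ times the probabilities with which Bob sends his messages in $C$. This involves neither $X_{>j}$ nor, when $t\ge1$, the message $U_t$. So on the event $J=j$, the conditional distribution $Q(Y_j=\cdot\mid X,Y_{>j},C)$ is determined by $(X_J,U_{<t})$. For $t=0$ it is simply $\mu(\cdot\mid X_J)$. Since entropy is at most cross entropy,
\[
mH(Y_J\mid X_J,U_{<t})\le\sum_j\E\log\frac1{Q(Y_j\mid X,Y_{>j},C)}=\E\log\frac1{Q(Y\mid X,C)}.
\]
On the other hand,
\[
mH(Y_J\mid X_J,U_{\le t})\ge\sum_jH(Y_j\mid X,Y_{>j},C)=H(Y\mid X,C).
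\]
Subtracting gives $m\theta_t\le\E\log\frac{P(Y\mid X,C)}{Q(Y\mid X,C)}\le\delta m$. If $U_t$ is Bob's, exchange $X$ and $Y$ and reverse the order of the coordinates. This proves the claim.

With \eqref{eq:marg} we obtain $D(\bar P\|P^\circ)\le(r+3)\delta$, and so $\Delta(\bar P,P^\circ)\le\sqrt{(r+3)\delta}$. The gain and the cost are each a signed sum of four entropies or conditional entropies of a single input. By Fact~\ref{fact:basic}(b), each changes by at most $4((r+3)\delta)^{1/4}\log(4|\Omega|)$ when $\bar P$ is replaced by $P^\circ$. Together with \eqref{eq:gainV}, \eqref{eq:costV} and \eqref{eq:single}, this shows that $P^\circ$ satisfies both inequalities of the theorem with error at most
\[
(r+7)\delta+4((r+3)\delta)^{1/4}\log(4|\Omega|)\le\xi.\eqno\qed
\]

\section{Proof of Theorem~\ref{thm:quantum}}\label{sec:quantum}

Take the state of Definition~\ref{def:state}, with $q$ to be chosen. Part (1) is Lemma~\ref{lem:qhonest}. For part (2), fix an $r$-round protocol on $N$ copies with Alice first.

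The last speaker hears nothing after round $r$, so we may assume that this player makes the final measurement immediately. The protocol then has $r+1$ stages, with outcomes $\omega_1,\dots,\omega_{r+1}$. The outcome $\omega_r$ includes the output of the last speaker, and $\omega_{r+1}$ is the other output. Alice performs the odd stages and Bob the even ones. The measurement operator of a sequence $\omega_{\le t}$ is a tensor product of two positive operators, which we call Alice's and Bob's \emph{effects}. A stage changes only the effect of the player who performs it.

From now on $i_t\in\F_d^N$ denotes the vector of level $t$ pointers of all the copies, and $|v;u\rangle$, $\tau_u$ and $O_{u,p}$ denote the corresponding tensor products. Let $P$ be the joint distribution of the pointers and outcomes. Let $Q$ be their distribution when each copy of $\mathsf{TC}$ is replaced by the maximally mixed state. Then
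\begin{equation}\label{eq:dom}
P\le4^NQ.
\end{equation}

Under $Q$ and given $i_{\le t}$, all registers after $\mathsf R_t$ are jointly maximally mixed. To see this, average over $i_{r-1}$, then over $i_{r-2}$, and so on. Averaging over all the pointers leaves a product state, so $K_A$ and $K_B$ are independent given $\Pi$ under $Q$. By Fact~\ref{fact:basic}(a), it suffices to show that $D(P\|Q)\le\eps N$.

\subsection{The Pointers Stay Hidden}

For $0\le t<r$ put $\lambda_t=d^NQ(i_t\mid i_{<t},\omega_{\le t})$. Thus $\lambda_0=1$.

\begin{lemma}\label{lem:structure}
Let $0\le t<r$.
\begin{enumerate}
\item[(a)] For every function $F\ge0$ of $(i_{<t},i_t,\omega_{\le t+1})$,
\[
\E_Q[F/\lambda_t]\le\E_Q\Big[d^{-N}\sum_{u\in\F_d^N}F(i_{<t},u,\omega_{\le t+1})\Big].
\]
\item[(b)] If $t\ge1$, there is a density matrix $\sigma$, determined by $(i_{\le t-2},\omega_{\le t})$, such that
\[
Q(i_t=v\mid i_{<t},\omega_{\le t})=\langle v;i_{t-1}|\,\sigma\,|v;i_{t-1}\rangle.
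\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given $i_{\le t}$, the state under $Q$ is a product over the registers. So the probability of a sequence of outcomes is a product of one factor for each player. Only the factor of the owner of level $t$ depends on $i_t$, and stage $t+1$ does not change that factor. Hence $Q(i_t\mid i_{<t},\omega_{\le t+1})=\lambda_t/d^N$, which gives (a).

For (b), take the effect of the owner of level $t$. Multiply it by the states of that player's registers other than $\mathsf R_t$, trace those registers out, and normalize the result to have trace one. The registers involved are $\mathsf R_{t-2},\mathsf R_{t-4},\dots$, whose states depend only on $i_{\le t-2}$, and later registers, which are maximally mixed. Bayes' rule gives the formula, with a normalizing constant that does not depend on the basis $i_{t-1}$.
\end{proof}

\begin{lemma}\label{lem:lambda}
$\E_P\log\lambda_{r-1}\le3(r-1)N$.
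\end{lemma}

\begin{proof}
Let $\sigma$ be a density matrix on $N$ registers of dimension $d$, and write $\sigma_S$ for its marginal on $S\subseteq[N]$. The $N$th tensor power of \eqref{eq:design} gives
\[
\sum_{u,v\in\F_d^N}\langle v;u|\sigma|v;u\rangle^2\le\Tr\big[(\sigma\otimes\sigma)(\mathsf I+\mathrm{SWAP})^{\otimes N}\big]=\sum_{S\subseteq[N]}\Tr\,\sigma_S^2\le2^N.
\]
Let $1\le t<r$. By Lemma~\ref{lem:structure}(b), the expectation of $\lambda_t$ under $Q$ given $(i_{<t},\omega_{\le t})$ is $d^N\sum_v\langle v;i_{t-1}|\sigma|v;i_{t-1}\rangle^2$. Here $\sigma$ does not depend on $i_{t-1}$. So Lemma~\ref{lem:structure}(a), applied at level $t-1$, gives $\E_Q[\lambda_t/\lambda_{t-1}]\le2^N$. By \eqref{eq:dom} and Jensen's inequality, $\E_P\log(\lambda_t/\lambda_{t-1})\le3N$. Sum over $t$.
\end{proof}

\subsection{The EPR Pairs Stay Hidden}

Fix all the pointers and outcomes, and write $u=i_{r-1}$. As in Lemma~\ref{lem:structure}(b), combine each player's final effect with the states of his or her registers $\mathsf R_t$, trace those registers out, and normalize. This gives density matrices $\sigma$ on the $N$ copies of $\mathsf T$ and $\sigma'$ on the $N$ copies of $\mathsf C$. The owner of $\mathsf T$ neither holds $\mathsf R_{r-1}$ nor performs stage $r+1$. So $\sigma$ is determined by $(i_{\le r-2},\omega_{\le r})$.

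For $p\in\{\mathsf I,\mathsf X,\mathsf Y,\mathsf Z\}^N$ put $c_p(u)=\Tr(\sigma O_{u,p})\in[-1,1]$. The likelihood ratio at the fixed point is
\begin{equation}\label{eq:ratio}
\frac PQ=(4\sqrt d)^N\,\Tr\big[(\sigma\otimes\sigma')\tau_u\big]=\sum_pc_p(u)\,\Tr(\sigma'p^\top)\le\sum_p|c_p(u)|.
\end{equation}

Let $S$ be the set of positions where $p$ is not $\mathsf I$, and write $|p|=|S|$. Then $c_p(u)$ depends only on $u_S$ and $\sigma_S$. By (O2), the $d^{|p|}$ operators $\bigotimes_{j\in S}O_{u_j,p_j}$ are orthogonal, and each has squared norm $(2\sqrt d)^{|p|}$. Put $\beta=\sqrt d/2$. Bessel's inequality and $\Tr\,\sigma_S^2\le1$ give
\[
d^{-N}\sum_uc_p(u)^2\le\beta^{-|p|}.
\]
Therefore $\Xi=\sum_p\beta^{|p|}c_p(u)^2$ has average at most $4^N$ over uniform $u$. Lemma~\ref{lem:structure}(a) at level $r-1$ gives $\E_Q[\Xi/\lambda_{r-1}]\le4^N$. By \eqref{eq:dom}, Jensen's inequality and Lemma~\ref{lem:lambda},
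\[
\E_P\log\Xi\le4N+3(r-1)N=(3r+1)N.
\]

For $0<a\le1/2$ we have $|c_p|\le|c_p|^{2a}\le(\Xi\,\beta^{-|p|})^a$. Summing over $p$ in \eqref{eq:ratio} gives $P/Q\le\Xi^a(1+3\beta^{-a})^N$. Hence
\[
D(P\|Q)\le\big(a(3r+1)+5\beta^{-a}\big)N.
\]
Take $a=\eps/(8r)$ and $q=1+\lceil a^{-1}\log(10/\eps)\rceil$. Since $\beta=2^{q-1}$, each of the two terms in parentheses is at most $\eps/2$. This proves part (2). The state has $O(rq)$ qubits, as claimed.

Finally, suppose that a protocol produces $\ell$ key bits, or $\ell$ EPR pairs, with error $o(1)$. In the second case, measure the pairs in the computational basis. Their target state is pure, so the outcomes are almost independent of the transcript. In both cases Fact~\ref{fact:basic}(b) gives $I(K_A;K_B\mid\Pi)\ge(1-o(1))\ell-O(1)$, so the rate is at most $\eps$. As before, a protocol with $r-1$ rounds is a special case of one with $r$ rounds and Alice first. \qed

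\begin{remark}
The hierarchy extends to quantum channels assisted by two-way classical communication. Alice's marginal of $\rho$ is maximally mixed, so $\rho$ is the Choi state of a channel $\mathcal M$ from Alice to Bob. Let $\mathcal N$ apply a uniformly random Pauli operator, then apply $\mathcal M$, and give Bob the name of the operator. Suppose that Alice speaks first and may use $\mathcal N$ any number of times in each of her rounds. With $r+1$ rounds each use gives an EPR pair: Alice sends half of a maximally entangled state, and Bob adds the name of the operator to the first message of Lemma~\ref{lem:qhonest}. With $r$ rounds the rate is at most $\eps$, because teleportation through $\rho$ simulates $\mathcal N$ using only a classical message from Alice.
\end{remark}

\end{document}
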